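\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Tail}{Tail}

\title{Optimal regularity in the obstacle problem\\ for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the regularity of solutions to the obstacle problem for the fractional $p$-Laplacian, for all $s\in(0,1)$ and $p>1$. Solutions inherit the modulus of continuity of the obstacle, up to and including the Lipschitz one. For smooth obstacles, their gradient is always H\"older continuous if and only if $\sigma=1-p(1-s)/2$ is positive. Where the gradient does not vanish, its optimal H\"older exponent is $\min\{\sigma,sp\}$, and this exponent is attained whenever $\sigma\neq sp$.
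\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the obstacle problem for the operator
\begin{equation}
\cL u(x)=\mathrm{p.v.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}\big(u(x)-u(y)\big)}{|x-y|^{n+sp}}\,dy ,
\end{equation}
where $n\ge1$, $s\in(0,1)$ and $p>1$. A solution is a weak supersolution which lies above an obstacle $h$ and satisfies $\cL u=0$ wherever it does not touch $h$. Korvenp\"a\"a, Kuusi and Palatucci \cite{KKP} constructed such solutions, also for kernels with measurable coefficients. They proved that continuity and H\"older continuity pass from the data to the solution, with a small unspecified exponent, and asked what the optimal regularity is. We address this question for the model operator $\cL$.

When $p=2$, solutions with smooth obstacles belong to $C^{1,s}$ and in general to no better H\"older class; see Silvestre \cite{Si} and Caffarelli, Salsa and Silvestre \cite{CSS}. This theory was extended to other linear operators in \cite{CRS,FRS}. Ros-Oton and Weidner \cite{RW} treated stable operators of order $2s$ whose kernel belongs to $L^q(\mathbb S^{n-1})$ with $q>n/(2s)$.

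For $p\ne2$, boundary continuity in the Dirichlet problem is now well understood \cite{KLL,KLW}. Interior regularity is less complete, even without an obstacle. After \cite{BLS,BDL}, the works of Biswas and Topp \cite{BT} and Biswas and Sen \cite{BS} showed that solutions of $\cL u=0$ are locally Lipschitz if $sp>p-2$. For $sp\le p-2$ the known H\"older exponents stop at $sp/(p-2)$. H\"older continuity of the gradient was proved by Giovagnoli, Jesus and Silvestre \cite{GJS} for $2\le p<2/(1-s)$, and by Zhang \cite{Z} for globally bounded solutions when $n\ge2$, $p<2$ and $sp>p-1$. With an obstacle, the strongest result we know is the Lipschitz estimate of Jesus, Sobral and Urbano \cite{JSU}, which concerns the parabolic problem with $2<p<2/(1-s)$.

Our results are governed by the number
\begin{equation}
\sigma=1-\frac{p(1-s)}2=\frac{sp-p+2}{2}.
\end{equation}
When it is positive, $2\sigma$ is the order of the linearization of $\cL$ at a nonconstant affine function. For $p=2$ it equals $s$. We prove the following interior results.

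\begin{itemize}
\item[--] For all $s$ and $p$, the modulus of continuity of $u$ is at most $C(\omega_h(r)+r)$, where $\omega_h$ is that of $h$. Thus $h\in C^{0,\beta}$ implies $u\in C^{0,\beta}$ for every $\beta\in(0,1]$ (Theorem~\ref{thm:lip}).
\item[--] If $\sigma>0$ and $h\in C^{1,\beta}$, then $u\in C^{1,\min\{\alpha,\beta\}}$ with $\alpha=\alpha(n,s,p)>0$ (Theorem~\ref{thm:grad}).
\item[--] Let $\sigma>0$ and $\sigma_*=\min\{\sigma,sp\}$. In the open set $\{\nabla u\ne0\}$ we have $u\in C^{1,\beta}$ if $\beta<\sigma_*$. There we also have $u\in C^{1,\sigma_*}$ if $\beta>\sigma_*$ and $\sigma\neq sp$ (Theorems~\ref{thm:noncrit} and~\ref{thm:opt}). In particular, for $p\ge2$ the solution is $C^{1,\,1-p(1-s)/2}$ away from its critical points.
\item[--] These statements are sharp already for affine obstacles (Theorem~\ref{thm:sharp}). If $\sigma\le0$, the gradient need not be H\"older continuous, and it can jump if $\sigma<0$. The exponent $\sigma_*$ cannot be increased. For $p>3$, $C^{1,\sigma}$ regularity can fail at critical points.
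\end{itemize}
We also obtain regularity of the free boundary near regular points (Corollary~\ref{cor:fb}). The choice $h\equiv-\infty$ is allowed. To our knowledge, even in that case the Lipschitz regularity is new for $sp\le p-2$, and the $C^{1,\alpha}$ regularity is new for $p<2$, $sp\le p-1$.

Several of our tools come from earlier work. Lemma~\ref{lem:IL} is a version of the Ishii--Lions method \cite{IL}, as developed for $\cL$ in \cite{BT,BS,GJS,JSU}. The splitting of blow-ups into bounded and large slopes, with a Liouville theorem for the former, appears in \cite{Z}. The classification of linear blow-ups through convexity and cones of monotonicity follows \cite{CSS,CRS,RW}, with Lemma~\ref{lem:second} replacing the semiconvexity estimates of \cite{RTW}. The blow-up selection and the half-space Liouville theorem are modelled on \cite{RS,AR}, and the improvement of flatness on \cite{DS}. There are two main new ingredients. For $\sigma\le0$ we take the ellipticity from the largest scale at which $u$ is steep (Lemma~\ref{lem:large}). For $\sigma>0$ we localize the maximum principle for the gradient by conformal changes of variables and reparametrizations of the values of $u$ (Lemma~\ref{lem:hopf}).

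Some questions remain open. We do not determine the best exponent $\alpha$ at critical points; it is bounded by the best exponent for solutions of $\cL u=0$, which is unknown. We do not decide whether $\sigma_*$ is attained when $\sigma=sp$, nor whether $u\in C^1$ when $\sigma=0$. Our proofs use the symmetries of the kernel and do not apply to measurable coefficients.

Section~\ref{sec:prel} collects notation and basic estimates. Section~\ref{sec:lip} proves the Lipschitz estimate, and Section~\ref{sec:entire} classifies entire solutions. Sections~\ref{sec:grad} and~\ref{sec:fb} deal with the gradient and the free boundary. The examples are in Section~\ref{sec:sharp}.

\section{Preliminaries}\label{sec:prel}

We write $J(t)=|t|^{p-2}t$, $K(z)=|z|^{-n-sp}$, and
\[
\theta=\min\{1,p-1\},\qquad \kappa=\min\{2\sigma,sp\}=2\sigma+\theta-1,\qquad N(\xi,m)=m(|\xi|+m)^{p-2}.
\]
The $\theta$-H\"older seminorm on a set $U$ is $[\,\cdot\,]_{\theta,U}$. For $0\le a<b\le\infty$ let
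\[
\cL_a^bu(x)=\int_{a<|z|<b}J\big(u(x)-u(x+z)\big)K(z)\,dz ,
\]
where we omit $a=0$ and $b=\infty$. For $a=0$ this is understood as the distribution
\[
\langle\cL^bu,\phi\rangle=\frac12\iint_{|x-y|<b}J\big(u(x)-u(y)\big)\big(\phi(x)-\phi(y)\big)K(x-y)\,dx\,dy .
\]
As usual, $\Tail(u;r)^{p-1}=r^{sp}\int_{|y|>r}|u|^{p-1}K\,dy$, and $L^{p-1}_{sp}(\R^n)$ is the space of functions in $L^{p-1}_{\rm loc}$ with finite tail.

Let $\Omega$ be open, and let $h$ be continuous in $\Omega$ or identically $-\infty$. A \emph{solution} in $\Omega$ is a function $u\in W^{s,p}_{\rm loc}(\Omega)\cap L^{p-1}_{sp}(\R^n)\cap C(\Omega)$ such that, in $\Omega$,
\[
u\ge h,\qquad \cL u=\mu\ge0,\qquad \mu\text{ is a measure carried by the contact set }\{u=h\}.
\]
The variational solution of \cite{KKP}, with exterior data $g$, has these properties \cite[Theorems 1 and 4, Corollary 1]{KKP}. Section~\ref{sec:sharp} uses two more facts about it, for $\Omega$ an interval and $g\ge h$ in $\Omega$. It is continuous across $\partial\Omega$ if $g$ is continuous near $\overline\Omega$, and it lies below $g$ if $g$ is a supersolution near $\overline\Omega$ \cite[Theorem 9, Proposition 1]{KKP}.

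If $u$ is bounded in $B_5$, then for $x\in B_3$
\begin{equation}\label{tail}
\cL_1u(x)=F(x,u(x)),\qquad F(x,t)=\int_{|y-x|>1}J(t-u(y))K(x-y)\,dy .
\end{equation}
The function $F$ is nondecreasing and locally $\theta$-H\"older in $t$. It is Lipschitz in $x$, with constant $C(|t|+\sup_{B_5}|u|+\Tail(u;5))^{p-1}$.

\begin{lemma}\label{lem:J}
Let $\xi\in\R^n$, $m>0$ and $t\in(0,1]$. Let $P,Q$ be functions on $S=\mathbb S^{n-1}$ with $|P-\xi\cdot z|\le m$, $|Q-\xi\cdot z|\le m$ and $|P-Q|\le2tm$. Then
\begin{equation}\label{J1}
\int_S|J(P)-J(Q)|\le CN(\xi,m)\,t^\theta .
\end{equation}
Put $\bar p=p$ if $p\le2$ and $\bar p=\min\{2,p-1\}$ if $p>2$, so that $\bar p>1$. If $m$ is bounded and $|\xi|,|q|$ lie in a compact subset of $(0,\infty)$, then
\begin{align}
\int_S|J(P)-J(Q)-J'(\xi\cdot z)(P-Q)|&\le Cm^{\bar p}t^\theta,\label{J2}\\
\int_S|J'(q\cdot z)-J'(\xi\cdot z)|&\le C|q-\xi|^{\bar p-1}.\label{J3}
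\end{align}
\end{lemma}
\begin{proof}
For $p\ge2$, use the mean value theorem and the local $(\bar p-1)$-H\"older continuity of $J'$. Let $p<2$. On $\{|\xi\cdot z|>2m\}$ we have $|J'|\le C|\xi\cdot z|^{p-2}$ and $|J''|\le C|\xi\cdot z|^{p-3}$ at all intermediate values, and we integrate these bounds. The remaining set has measure at most $Cm/(|\xi|+m)$, and on it $|J(P)-J(Q)|\le C(tm)^{p-1}$. Under the additional assumptions, the integral of $J'(\xi\cdot z)$ over that set is at most $Cm^{p-1}$. For \eqref{J3}, use the same splitting with $m=|q-\xi|$.
\end{proof}

If $u-\xi\cdot x$ has Lipschitz constant at most $m(\rho)$ in $B_{2\rho}(x_0)$, then \eqref{J1} and polar coordinates give
\begin{equation}\label{far}
[\cL_a^bu]_{\theta,B_a(x_0)}\le C\int_a^bN(\xi,m(\rho))\,\rho^{-1-\kappa}\,d\rho .
\end{equation}

\begin{lemma}\label{lem:touch}
Let $u\in W^{s,p}(B_{2\delta}(x_0))$ be continuous, and let $\cL^\delta u\le F$ near $x_0$ with $F$ continuous. Suppose that $u-\varphi$ attains its maximum over $B_{2\delta}(x_0)$ at $x_0$. Here $\varphi\in C^2$, $|D^2\varphi|\le M$, and $q=\nabla\varphi(x_0)$ satisfies $0<M\delta\le|q|$. Then
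\[
F(x_0)\ge-CM|q|^{p-2}\delta^{2-2\sigma}.
\]
\end{lemma}
\begin{proof}
After adding $M|x-x_0|^2$ to $\varphi$, the maximum is strict. Comparing $\varphi$ with its tangent planes in \eqref{J1} gives $|\cL^\delta\varphi|\le CM|q|^{p-2}\delta^{2-2\sigma}$ near $x_0$. Let $\phi=(u-\varphi-\max(u-\varphi)+\eps)_+$. Since $\phi$ is a nondecreasing function of $u-\varphi$, we have $\langle\cL^\delta\varphi,\phi\rangle\le\langle\cL^\delta u,\phi\rangle\le\int F\phi$. Divide by $\int\phi$ and let $\eps\to0$.
\end{proof}

For $\sigma>0$ and $\xi\ne0$, the linearization of $\cL$ at $\xi\cdot x$ is
\[
L_\xi v(x)=\mathrm{p.v.}\int\big(v(x)-v(x+z)\big)K_\xi(z)\,dz,\qquad K_\xi(z)=J'(\xi\cdot z)K(z).
\]
We truncate it in the same way as $\cL$. The kernel is even, homogeneous of degree $-n-2\sigma$, integrable on the sphere and positive almost everywhere. We use four standard facts.

\begin{itemize}
\item[(L1)] On functions of $t=x\cdot\nu$, the operator $L_\xi$ is a positive multiple of the one-dimensional $(-\Delta)^\sigma$. For $0<\gamma<2\sigma$ and $t>0$ we have $(-\Delta)^\sigma t_+^\gamma=c_\gamma t^{\gamma-2\sigma}$, where $c_\gamma$ has the sign of $\sigma-\gamma$. On the whole line, $(-\Delta)^\sigma t_+^\sigma=-c|t|^{-\sigma}\chi_{\{t<0\}}$ with $c>0$.
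\item[(L2)] If $L_\xi W\le C_0$ near $x_0$ in distributions, $W$ is continuous there, and $W-\varphi$ has a local maximum at $x_0$ with $\varphi\in C^2$, then $L_\xi^\delta\varphi(x_0)+L_{\xi,\delta}W(x_0)\le C_0$ for small $\delta$. This follows by mollification.
\item[(L3)] If $L_\xi w=f$ in $B_1$, then $\|w\|_{C^\sigma(B_{1/2})}\le C(\|w\|_{L^\infty(\R^n)}+\|f\|_{L^\infty(B_1)})$. This is contained in \cite[Theorem 1.1]{RS}.
\item[(L4)] For $\lambda<1+\kappa$ and $|\tau|\le R/2$, the splitting used in Lemma~\ref{lem:J} gives
\[
\int_{|z|>R}|K_\xi(z+\tau)-K_\xi(z)|\,|z|^\lambda\,dz\le C|\tau|^\theta R^{\lambda-1-\kappa}.
\]
Hence, if $|v|\le C(1+|x|)^\lambda$, then $L_\xi v$ is defined modulo constants, by testing with functions of mean zero. In dimension one $\lambda<1+2\sigma$ suffices.
\end{itemize}

\section{Lipschitz regularity}\label{sec:lip}

In this section $s\in(0,1)$ and $p>1$ are arbitrary.

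\begin{theorem}\label{thm:lip}
Let $u$ be a solution in $\Omega\supset\overline{B_2}$. Let $\omega_h$ be the modulus of continuity of $h$ in $B_1$, with $\omega_h=0$ if $h\equiv-\infty$. There are $C=C(n,s,p)$ and $M<\infty$ such that
\[
|u(x)-u(y)|\le C\,\omega_h(|x-y|)+CM|x-y|\qquad\text{for }x,y\in B_{1/10}.
\]
If $\sigma>0$, one can take $M=\sup_{B_2}|u|+\Tail(u;2)$. If $\sigma\le0$, then $M$ depends on $u$, and one can take $M=\|u\|_{L^\infty(\R^n)}$ when this is finite.
\end{theorem}

We need one lemma for each sign of $\sigma$. The first is uniform with respect to a slope $\xi$, which will matter later.

\begin{lemma}\label{lem:IL}
Let $\sigma>0$, $\eta\in(0,1)$ and $\Lambda\ge1$. There is $a_0=a_0(n,s,p,\eta,\Lambda)>0$ with the following property. Let $u\in W^{s,p}(B_5)$ and $f$ be continuous, with $\cL^1u\ge f$ in $B_3$ and equality outside a closed set $\Gamma$. Let $v=u-\xi\cdot x$, $\eps\ge0$ and $b\in[0,1]$. Assume that, for $x,y\in B_5$,
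\begin{itemize}
\item[(i)] $v(x)-v(y)\le\eps+\min\{|x-y|,\ b|x-y|+a_0\}$;
\item[(ii)] $v(x)-v(y)\le\eps+b|x-y|$ if $x\in\Gamma$;
\item[(iii)] $f(x)-f(y)\le\Lambda N(\xi,1)|x-y|^\theta$ if $x,y\in B_3$ and $v(x)>v(y)$.
\end{itemize}
Then $v(x)-v(y)\le\eps+(b+\eta)|x-y|$ in $B_1$.
\end{lemma}
\begin{proof}
Write $N=N(\xi,1)$ and $\vartheta=\min\{\kappa,\theta\}/4$. Fix an integer $m\ge1/\vartheta$ and $\gamma>0$ with
\begin{equation}\label{gamma}
(n+p)\gamma<\vartheta\min\{1,2-2\sigma\}.
\end{equation}
Choose $b'\in[b+\eta/4,b+\eta]$ with $|b'-|\xi||\ge\eta/4$. Put $\omega(r)=b'r-r^{1+\gamma}$ and $r_1=(\eta/8)^{1/\gamma}$, so that $\omega(r)\ge(b+\eta/8)r$ on $[0,r_1]$. Let $\psi=\psi_0^m$, where $0\le\psi_0\le1$ is smooth, vanishes in $B_1$ and equals $1$ outside $B_2$. If $a_0\le\eta r_1$, then by (i) it suffices to prove that
\[
v(x)-v(y)-\eps-\omega(|x-y|)-\psi(x)\le0\qquad\text{for }|x|\le3,\ |x-y|\le r_1 .
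\]
Suppose that this function has a positive maximum at $(\bar x,\bar y)$, and write $\bar x-\bar y=ae$ with $|e|=1$. By (i) and (ii), $0<a<8a_0/\eta$, $\psi(\bar x)<a$, $|\bar x|<2$ and $\bar x\notin\Gamma$. We reach a contradiction for small $a$. Set
\begin{equation}\label{PQ}
P(z)=u(\bar x)-u(\bar x+z),\qquad Q(z)=u(\bar y)-u(\bar y+z).
\end{equation}
The maximum provides functions touching $u$ from above at $\bar x$ and from below at $\bar y$. Their Hessians are $O(1/a)$. Their gradients are $\xi+b'e+o(1)$, hence comparable to $1+|\xi|$. Lemma~\ref{lem:touch} with $\delta=a^{1+\vartheta}$, applied to $u$ and to $-u$, gives together with (iii)
\begin{equation}\label{ILmain}
\int_{\delta<|z|<1}\big(J(P)-J(Q)\big)K\,dz\le CNa^{1-2\sigma}\big(a^\kappa+a^{\vartheta(2-2\sigma)}\big).
\end{equation}

We first bound the negative part of the integrand. For $|z|\le1$,
\[
P+\xi\cdot z\ge-C|z|,\qquad Q+\xi\cdot z\le C|z| .
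\]
For $|z|\le a$ this follows from maximality. For $|z|\ge a$ it follows from (i) and $v(\bar x)-v(\bar y)>\eps$. The same facts give $Q-P\le\psi(\bar x+z)-\psi(\bar x)$ and $Q-P\le a$. Use the first bound for $|z|\le a^{1/m}$ and the second otherwise, to get $Q-P\le Ca^{1-1/m}|z|$. Where $P<Q$, both $P$ and $Q$ are within $C|z|$ of $-\xi\cdot z$. By \eqref{J1}, the negative part contributes at most
\[
CNa^{\theta-1/m}\int_\delta^1r^{-2\sigma}dr\le CNa^{1-2\sigma}\big(a^{\kappa-1/m}+a^{\theta-1/m-\vartheta}\big)|\log a|\le CNa^{1-2\sigma+\vartheta}.
\]

Now let $z$ belong to the ball $G=B_{a^{1+\gamma}}(ae/2)$, and put $Q_0(z)=-\xi\cdot z+\omega(|ae-z|)-\omega(a)$. Maximality gives $Q\le Q_0$ and
\[
P-Q_0\ge2\omega(a)-\omega(|ae+z|)-\omega(|ae-z|)-Ca^{2-1/m}\ge ca^{1+\gamma}.
\]
Here we used $|ae+z|+|ae-z|=2a+O(a^{1+2\gamma})$. Since $\nabla Q_0=-\xi-b'e+O(a^\gamma)$, on half of $G$ we have
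\[
c(1+|\xi|)a^{1+\gamma}\le|Q_0|\le C(1+|\xi|)a .
\]
There $J(P)-J(Q)\ge cNa^{p-1+p\gamma}$. So the positive part contributes at least $cNa^{1-2\sigma+(n+p)\gamma}$. By \eqref{gamma}, this contradicts \eqref{ILmain} when $a_0$ is small.
\end{proof}

\begin{lemma}\label{lem:large}
Let $\sigma\le0$. There is $a_0=a_0(n,s,p)>0$ with the following property. Let $u$ be a solution in a neighborhood of $\overline{B_5}$ with $\osc_{B_5}u\le a_0$, and let $\eps\ge0$. Assume that $u(x)-u(y)\le\eps+|x-y|$ in $B_5$, and that $u(x)-u(y)\le\eps+|x-y|/4$ if $x$ is a contact point. Assume also that
\begin{equation}\label{farcond}
\int_{|y|>5}U^{p-1}|y|^{-n-sp-1}\,dy\le a_0\int_{\R^n}U^{p-2}(1+|y|)^{-n-sp}\,dy
\end{equation}
for every $U=|u-t_1|+|u-t_2|$ with $t_1,t_2\in u(B_5)$. Then $u(x)-u(y)\le\eps+|x-y|/4$ in $B_1$.
\end{lemma}
\begin{proof}
Note that $p>2$. Let $1/4\le\zeta\le1$ be smooth, equal to $1/4$ in $B_1$ and to $1$ outside $B_2$. Suppose that $u(x)-u(y)-\eps-\zeta(x)|x-y|$ has a positive maximum over $\overline{B_5}\times\overline{B_5}$ at $(\bar x,\bar y)$. Then $|\bar x|<2$, the point $\bar x$ is not a contact point, and $a=|\bar x-\bar y|\in(0,4a_0]$. Moreover $D=u(\bar x)-u(\bar y)>\eps+a/4$.

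Define $P,Q$ by \eqref{PQ}. For $|z|\le1$, maximality gives $P\ge-C|z|$, $Q\le C|z|$ and $P-Q\ge-Ca|z|$. Hence $J(P)-J(Q)\ge-Ca|z|^{p-1}$. For $2a\le\rho\le1$, let $K_\rho(z)=\max\{|z|,\rho\}^{-n-sp}$. Apply Lemma~\ref{lem:touch} at both points, let $\delta\to0$, and use the last bound on the support of $K-K_\rho$. We get
\[
\int\big(J(P)-J(Q)\big)K_\rho\,dz\le Ca\rho^{1-2\sigma}.
\]
The left side equals
\[
\int\big[J(u(\bar x)-u)-J(u(\bar y)-u)\big]K_\rho(y-\bar x)\,dy+\int J(u(\bar y)-u)\big[K_\rho(y-\bar x)-K_\rho(y-\bar y)\big]dy .
\]
Put $U=|u-u(\bar x)|+|u-u(\bar y)|\ge D$ and $I=\int U^{p-2}K_\rho(y-\bar x)\,dy$. The first integral above is at least $caI$. Therefore
\begin{equation}\label{gain}
I\le C\rho^{1-2\sigma}+C\int_{|y-\bar x|>\rho/2}\frac{U}{|y-\bar x|}\,U^{p-2}K_\rho(y-\bar x)\,dy .
\end{equation}

Fix a small $\lambda\le1/4$, and let $a_0$ be much smaller than $\lambda$. Let $y_0$ be a point farthest from $\bar x$ among those $y\in\overline{B_5}$ with $U(y)\ge\lambda|y-\bar x|$. Choose $\rho=2|y_0-\bar x|$. Since $D\le U\le2a_0$ in $B_5$, we have $2a\le\rho\le4a_0/\lambda$. By this choice and \eqref{farcond}, the last term in \eqref{gain} is at most $C(\lambda+a_0)I\le I/2$.

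On the other hand, $U\ge\eps$ everywhere. So for $|y-y_0|\le\lambda\rho/8$,
\[
\lambda\rho/2\le U(y_0)\le U(y)+2\eps+\lambda\rho/4\le3U(y)+\lambda\rho/4 .
\]
Thus $I\ge c(\lambda)\rho^{-2\sigma}$, and \eqref{gain} gives $\rho\ge c(\lambda)$. This is false for small $a_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Suppose that $h(x)-h(y)\le\eps+H|x-y|$ in $B_1$, with $\eps>0$. The same inequality then holds for $u$ when $x$ is a contact point. Let
\[
[u]_V=\sup_{x\ne y\in V}\frac{(u(x)-u(y)-\eps)_+}{|x-y|}.
\]
This is finite for $V=B_1$, by uniform continuity. We claim that
\begin{equation}\label{absorb}
[u]_{B_r(x_0)}\le\tfrac14[u]_{B_{5r}(x_0)}+C(H+M/r)\qquad\text{if }B_{5r}(x_0)\subset B_1 .
\end{equation}
Consider $u(x_0+rx)/(rS)$, where $S=[u]_{B_{5r}(x_0)}+8H+C_1M/r$ and $C_1$ is large.

If $\sigma>0$, apply Lemma~\ref{lem:IL} with $\xi=0$ and $b=\eta=1/8$. Condition (iii) follows from \eqref{tail}.

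If $\sigma\le0$, apply Lemma~\ref{lem:large}. In the original variables, \eqref{farcond} reads
\[
\int_{|y-x_0|>5r}U^{p-1}|y-x_0|^{-n-sp-1}dy\le a_0S\int U^{p-2}(r+|y-x_0|)^{-n-sp}dy .
\]
The part of the left side where $|u|\le M$ is controlled, since there $U/|y-x_0|\le M/r$. This suffices for bounded $u$. In general, let $M_0=\sup_{B_2}|u|+\Tail(u;2)$. The part outside $B_2$ is at most $CM_0^{p-1}$. The integral on the right is at least $c\iota$, where
\[
\iota=\min_{|t|\le M_0}\int|u-t|^{p-2}(1+|y|)^{-n-sp}dy .
\]
This is positive unless $u$ is constant, and $M=M_0+M_0^{p-1}/\iota$ works. This proves \eqref{absorb}.

Let $T=\sup\{r[u]_{B_r(x)}:B_{10r}(x)\subset B_1\}<\infty$. For $y,y'$ in such a ball $B_r(x)$, either $|y-y'|\ge r/10$, or \eqref{absorb} applies in $B_{r/10}(y)$. Hence $T\le T/2+C(H+M)$, and so $[u]_{B_{1/10}}\le C(H+M)$. Given $d=|x-y|$, the subadditivity of $\omega_h$ allows $H=\omega_h(d)/d$ and any $\eps>\omega_h(d)$. The theorem follows.
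\end{proof}

\section{Entire solutions}\label{sec:entire}

Until Section~\ref{sec:sharp} we assume $\sigma>0$. Blow-up limits need not have a finite tail, so we use the following notion. Let $h$ be affine or identically $-\infty$. A locally Lipschitz function $u\ge h$ on $\R^n$ is an \emph{entire solution} for $\cL$ if there is a measure $\mu\ge0$, carried by $\{u=h\}$, such that
\[
f_R=\cL^Ru-\mu\quad\text{is a function, and}\quad [f_R]_{\theta,B}\to0\ \text{ as }R\to\infty\ \text{ for every ball }B .
\]
Entire solutions for $L_\xi$ are defined in the same way. Both notions are invariant under translations and dilations.

\begin{theorem}\label{thm:liou}
Every globally Lipschitz entire solution for $\cL$ is affine.
\end{theorem}

\begin{theorem}\label{thm:class}
Let $v$ be an entire solution for $L_\xi$ with $|\nabla v|\le C(1+|x|)^\gamma$, where $0\le\gamma<\min\{1,2\sigma\}$. Then either $v$ is affine, or $h$ is affine and $v=h+\ell_+^{1+\sigma}$ for a nonconstant affine function $\ell$.
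\end{theorem}

We begin with compactness.

\begin{lemma}\label{lem:comp}
Let $u_k=\xi_k\cdot x+v_k$ be defined in balls exhausting $\R^n$, with $v_k$ locally uniformly bounded and Lipschitz. Let $u_k\ge h_k$, and let $\mu_k\ge0$ be carried by $\{u_k=h_k\}$. Put $N_k=N(\xi_k,1)$ and $f_{k,R}=\cL^Ru_k-\mu_k$. Assume that, for every ball $B$,
\begin{equation}\label{adm}
\osc_B\nabla h_k\to0\quad(\text{or }h_k\equiv-\infty),\qquad \lim_{R\to\infty}\limsup_{k\to\infty}N_k^{-1}[f_{k,R}]_{\theta,B}=0 .
\end{equation}
Then, along a subsequence, $v_k\to v$ locally uniformly and the following hold.
\begin{itemize}
\item[(a)] Either $\xi_k\to\xi$ and $\xi\cdot x+v$ is an entire solution for $\cL$, or $|\xi_k|\to\infty$, $\xi_k/|\xi_k|\to\xi$ and $v$ is an entire solution for $L_\xi$. The limit obstacle is $-\infty$ unless all the contact sets meet a fixed ball.
\item[(b)] If $v$ is not affine, then $f_{k,1}/N_k$ is locally uniformly bounded.
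\item[(c)] If $v$ is affine, then $\nabla v_k\to\nabla v$ in $L^\infty_{\rm loc}$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that the contact sets meet a fixed ball. At those contact points $|\nabla h_k-\xi_k|\le C$. So $h_k-\xi_k\cdot x$ converges in $C^1_{\rm loc}$ to an affine function $h$ which touches $v$ from below. Otherwise we may assume that the contact sets leave every ball, and we put $h=-\infty$.

The distributions $\cL^Ru_k/N_k$ converge to a positive multiple of $\cL^R(\xi\cdot x+v)$, or to $L^R_\xi v$. In the first case this is dominated convergence. In the second it follows from \eqref{J2} and \eqref{J3}, applied to $u_k/|\xi_k|$ with $m=C/|\xi_k|$. By \eqref{far} and \eqref{adm}, the H\"older seminorms of $f_{k,R}/N_k$ are locally bounded for each $R$.

If $v$ is affine, (a) holds with $\mu=0$. Otherwise we test in a ball where $v>h$, and find that $f_{k,R}/N_k$ is locally bounded. Then $f_{k,R}/N_k$ and $\mu_k/N_k$ converge along a subsequence. This gives (a) and (b).

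If $v$ is affine, then either $h=v$ or $h=-\infty$. Let $S\ge1$ bound the Lipschitz constants of $v_k-v$ in $B_5(x_0)$. For any $\eta$ and large $k$, Lemma~\ref{lem:IL} applies to $u_k/S$ with slope $(\xi_k+\nabla v)/S$, $\eps=0$ and $b=\eta$. This gives (c).
\end{proof}

By \eqref{far}, the lemma applies with $\xi_k=0$ to any locally bounded sequence of entire solutions for $\cL$ with a common Lipschitz constant.

\subsection{The nonlinear operator}

\begin{lemma}\label{lem:smp}
Let $u$ be an entire solution for $\cL$ with $\partial_eu\le q\cdot e$ almost everywhere. If $\nabla u=q$ in a ball without contact points, then $\partial_eu\equiv q\cdot e$.
\end{lemma}
\begin{proof}
Let $\bar x$ and $\bar y=\bar x-\tau e$ lie in the ball, with $\tau>0$, and use \eqref{PQ}. Then $P\ge Q$, with equality near $z=0$, and
\[
\int_{B_R}(J(P)-J(Q))K\,dz=f_R(\bar x)-f_R(\bar y)\to0 .
\]
So $P\equiv Q$.
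\end{proof}

The next lemma treats an extremal slope which is only approached.

\begin{lemma}\label{lem:hopf}
Let $u_k\to u$ locally uniformly, where the $u_k$ are entire solutions for $\cL$ with $\nabla u_k\in\overline{B_b(\xi)}$ almost everywhere. Let $q=\xi+be$, with $b>0$ and $|e|=1$. Assume that the obstacles are all $-\infty$, or all have the same slope $\zeta\ne q$. Assume that $u_k$ is differentiable at $0$ and $\nabla u_k(0)\to q$.

Let $\psi:\R\to\R$ and $Y:\R^n\to\R^n$ be smooth and constant outside a compact set. Suppose that $DY+DY^T$ is a multiple of the identity at each point of $B_3$, and that for some $c>0$ and all large $k$
\begin{equation}\label{loc}
q\cdot Y-\psi(u_k)\ge c\ \text{ at }0,\qquad q\cdot Y-\psi(u_k)\le-c\ \text{ outside }B_1 .
\end{equation}
Then $\nabla u\equiv q$.
\end{lemma}
\begin{proof}
If $u$ is affine, use Lemma~\ref{lem:comp}(c). Suppose it is not. Then the functions $f_{k,1}$ are locally uniformly bounded. Choose $\eta=\eta_k\to0^+$ with $|\nabla u_k(0)-q|=o(\eta)$. Let $\Phi$ be the flow of $e+\eta Y$ at a time $\tau=\tau_k\le\eta_k$, to be taken small. Then $\Phi(x)-x-\tau e=O(\tau\eta)$ in $C^2(\R^n)$, and $\Phi$ is a translation outside a fixed ball. For $x\in B_2$, the matrix $D\Phi(x)$ is a number $\lambda(x)=1+O(\tau\eta)$ times a rotation. Put
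\[
\tilde u=u_k\circ\Phi,\qquad \hat u=u_k+\tau q\cdot e+\tau\eta\,\psi(u_k),\qquad w=\tilde u-\hat u .
\]
We have
\[
u_k(\Phi(x))-u_k(x)\le\xi\cdot(\Phi(x)-x)+b|\Phi(x)-x|=\tau q\cdot(e+\eta Y(x))+O(\tau\eta^2).
\]
By \eqref{loc}, $w<0$ outside $B_1$, while $w(0)>0$ if $\tau_k$ is small enough.

If $u_k$ has a contact point, then $\zeta\in\overline{B_b(\xi)}$, so $\zeta\cdot e<q\cdot e$. If $\Phi(x)$ is a contact point, then $w(x)\le\tau(\zeta-q)\cdot e+C\tau\eta<0$. Thus $\Phi$ maps $\{w>0\}$ into the non-contact set. We claim that, with $C$ independent of $k$ and $R\ge2$,
\begin{equation}\label{deform}
\cL^R\tilde u-\cL^R\hat u\le f_{k,R}\circ\Phi-f_{k,R}+C\tau\eta\qquad\text{in }\{w>0\}.
\end{equation}

Consider first $\cL^1\tilde u$. The change of variables $\Phi$ multiplies the kernel in the weak formulation by the symmetric factor
\[
\Theta(x,y)=\frac{K(\Phi(x)-\Phi(y))}{K(x-y)}\det D\Phi(x)\det D\Phi(y).
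\]
For $x\in B_1$ and $|x-y|\le2$, conformality gives $\Theta(x,y)=\lambda(x)^{n-sp}+O(\tau\eta|x-y|)$. Let $\phi\ge0$ be supported in $\{w>0\}$, and test the equation of $u_k$ with $(\lambda^{sp-n}\phi)\circ\Phi^{-1}$. After the change of variables, the increment of the test function times $\Theta$ is
\[
\phi(x)-\phi(y)+O(\tau\eta|x-y|)\big(\phi(x)+\phi(y)\big).
\]
Since $\tilde u$ is Lipschitz and $|z|^pK(z)$ is locally integrable, the error is $O(\tau\eta)\int\phi$. So is the error from moving the truncation at $|x-y|=1$. Hence
\[
\cL^1\tilde u=\lambda^{sp}f_{k,1}\circ\Phi+O(\tau\eta)=f_{k,1}\circ\Phi+O(\tau\eta).
\]

Similarly, $J(\hat u(x)-\hat u(y))$ equals $J(u_k(x)-u_k(y))$ times a symmetric factor. This factor is $(1+\tau\eta\psi'(u_k(x)))^{p-1}+O(\tau\eta|x-y|)$. The same argument and $\mu_k\ge0$ give $\cL^1\hat u\ge f_{k,1}-C\tau\eta$.

It remains to consider $|z|=|x-y|>1$. In $\cL_1^R\tilde u-(\cL_1^Ru_k)\circ\Phi$ the kernels differ by $O(\tau\eta|z|^{-1}K)$, and the domains differ by shells of width $O(\tau\eta)$. In $\cL_1^R\hat u-\cL_1^Ru_k$ the integrands differ by $O(\tau\eta|z|^{(p-2)_+}K)$, because $\psi$ is bounded and Lipschitz. As $\sigma>0$, both differences are $O(\tau\eta)$ uniformly in $R$. This proves \eqref{deform}.

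Fix $\rho>1$ such that $u$ is not constant in $B_\rho$. Test \eqref{deform} with $(w-\max w+\eps)_+$. Every pair $(x,y)$ contributes a nonnegative amount to the left side. So we may keep only the pairs in $B_\rho\times B_\rho$, and replace $K$ there by a positive constant. Let $R\to\infty$ and then $\eps\to0$. We obtain a maximum point $x_k\in B_1$ of $w$ with
\[
\int_{B_\rho}\big[J(\tilde u(x_k)-\tilde u(y))-J(\hat u(x_k)-\hat u(y))\big]dy\le C\tau\eta .
\]
The integrand is nonnegative. We may assume $x_k\to x_\infty$. Choose a closed ball $B'\subset B_\rho$ on which $u\ne u(x_\infty)$. On $B'$ the integrand is at least $c(w(x_k)-w(y))\ge-cw(y)$. Since $-w/\tau$ converges weakly to $q\cdot e-\partial_eu\ge0$, we get $\partial_eu=q\cdot e$ in $B'$. Because $\nabla u\in\overline{B_b(\xi)}$, this means $\nabla u=q$ in $B'$. As $q\ne\zeta$, the interior of $B'$ has no contact points. Lemma~\ref{lem:smp} now gives $\nabla u\equiv q$, contrary to our assumption.
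\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liou}]
Let $G$ be the essential range of $\nabla u$, and suppose that it has more than one point. Let $\zeta=\nabla h$ if there are contact points. Otherwise replace $h$ by $-\infty$ and put $\zeta=0$.

\emph{Case 1: some $q\in G\setminus\{0,\zeta\}$ is a farthest point of $G$ from some $\xi\in\R^n$.} We may assume $|q|=1$. Choose points of differentiability $x_k$ with $\nabla u(x_k)\to q$. Let $r_k$ be the largest $r\le k(1+|x_k|)$ such that
\[
\sup_{x\in B_4}\Big|\frac{u(x_k+rx)-u(x_k)}{r}-q\cdot x\Big|\le\frac14 ,
\]
and let $u_k(x)=(u(x_k+r_kx)-u(x_k))/r_k$. Let $\chi$ be a cutoff equal to $1$ in $B_3$ and supported in $B_4$, and take
\[
Y=\chi\,\big(2(q\cdot x)x-|x|^2q\big)-(1-\chi)q .
\]
Take $\psi\ge-1/4$ with $\psi(t)=4t^2-1/4$ for $|t|\le5$. For $1\le|x|\le4$,
\[
\psi(u_k)-2(q\cdot x)^2+|x|^2\ge|x|^2-4(u_k-q\cdot x)^2-\tfrac14\ge\tfrac12 .
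\]
So \eqref{loc} holds with $c=1/4$, and Lemma~\ref{lem:hopf} gives $u_k\to q\cdot x$. The supremum defining $r_k$ is continuous in $r$, so $r_k=k(1+|x_k|)$ for large $k$. The balls $B_{r_k}(x_k)$ then exhaust $\R^n$, and Lemma~\ref{lem:comp}(c) gives $G=\{q\}$. This is a contradiction.

\emph{Case 2: every farthest point is $0$ or $\zeta$.} Letting $|\xi|\to\infty$ shows that $G$ lies in the segment $[0,\zeta]$. So $\zeta\ne0$, and the choice $\xi=\zeta$ shows that $0\in G$. We may assume $\zeta=e_1$ and $u(x)=U(x_1)$, with $0\le U'\le1$. By Fubini's theorem, $U$ is an entire solution in dimension one. Indeed, the two truncated kernels differ by $O(R^{-1-sp})$, which changes $[f_R]_\theta$ by $O(R^{-\kappa})$.

The function $U-h$ is nonnegative and nonincreasing. So, after translations, $h(t)=t$ and the contact set is $[0,\infty)$. Choose $t_k<0$ with $U'(t_k)\to0$, and put $U_k(t)=U(|t_k|(t-1))/|t_k|$. A subsequence converges to a nondecreasing entire solution $U_\infty$, equal to $t-1$ for $t\ge1$. By Lemma~\ref{lem:smp} with $q=0$ and $e=-1$, it is not constant on any interval.

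Apply Lemma~\ref{lem:hopf} with $\xi=b=1/2$, $e=-1$ and $Y=0$. Take $\psi=-1$ near $U_\infty(0)$, and $\psi=1$ outside a compact subset of $(U_\infty(-1),U_\infty(1))$. We get $U_\infty'\equiv0$, which is false.
\end{proof}

\subsection{The linearized operator}

In this subsection $L=L_\xi$.

\begin{lemma}\label{lem:second}
Let $v$ be continuous with $|v|\le C(1+|x|)^\lambda$, where $0<\lambda<2$. Let $W=\pm(v(\cdot+\tau)+v(\cdot-\tau)-2v)$. Assume that either $\lambda<1+\kappa$, or $|W|\le C(1+|x|)^\gamma$ with $\gamma<2\sigma$. If $LW\le0$ in $\{W>0\}$, then $W\le0$.
\end{lemma}
\begin{proof}
Constants may depend on $\tau$. Let $\lambda'>0$ exceed the order of growth of $W_+$, and let $\psi=(R^2+|x|^2)^{\lambda'/2}$ with $R\ge1+|\tau|$. Suppose that $W-\eps\psi$ has a positive maximum at $x_0$, and put $\rho=2(R+|x_0|)$.

Given $A>0$, there is an even $H\in C_0^\infty(B_1\setminus\{0\})$ with $0\le H\le K_\xi$ and $\int H=A$. Let $H_\rho(z)=\rho^{-n-2\sigma}H(z/\rho)$. We evaluate $LW(x_0)\le0$ by (L2), splitting the kernel into three parts.

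\begin{itemize}
\item[--] The part $H_\rho$ gives at least $A\rho^{-2\sigma}W(x_0)-C_A\rho^{\lambda-2-2\sigma}$, after moving the second difference onto $H_\rho$.
\item[--] The part $K_\xi-H_\rho$ on $B_\rho$ gives at least $-C\eps\rho^{\lambda'-2\sigma}$, by maximality, with $C$ independent of $A$.
\item[--] The part outside $B_\rho$ gives at least $-C\eps\rho^{\lambda'-2\sigma}$ if $\lambda'<2\sigma$, again by maximality. If instead $\lambda<1+\kappa$, it gives at least $-C\rho^{\lambda-\theta-2\sigma}$, by (L4).
\end{itemize}
Put $d=2$ in the first alternative and $d=\theta$ in the second. Since $W(x_0)>\eps\psi(x_0)\ge c\eps\rho^{\lambda'}$, a large $A$ yields $\eps\rho^{\lambda'}\le C\rho^{\lambda-d}$. When $\lambda'\ge\lambda-d$, this forces $\eps\le CR^{\lambda-d-\lambda'}$. Therefore $W\le CR^{\lambda-d}$ in $B_R$.

If $\lambda<1+\kappa$, use this first with $\lambda'>\lambda$ and $d=\theta$. It shows that $W_+$ has order of growth less than $2\sigma$. In either case we may then take $\lambda'<2\sigma$ and $d=2$, and let $R\to\infty$.
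\end{proof}

\begin{lemma}\label{lem:1d}
Let $V\in C(\R)$ vanish for $t\le0$, with $|V|\le C(1+|t|)^\lambda$ and $0<\lambda<1+2\sigma$. If $(-\Delta)^\sigma V$ is constant in $(0,\infty)$, in the sense of {\rm(L4)}, then $V=t_+^\sigma(a+bt)$.
\end{lemma}
\begin{proof}
On $(0,R)$, the function $(-\Delta)^\sigma(V\chi_{\{t<T\}})$ is a constant plus a term which tends uniformly to $0$ as $T\to\infty$. The function $(t(R-t))_+^\sigma$ has constant fractional Laplacian on $(0,R)$ \cite{Ge}. The Poisson kernel of this interval is $c\,(t(R-t))^\sigma(y(y-R))^{-\sigma}|y-t|^{-1}$ \cite{La}. In the resulting representation we subtract $1/y$ from $1/(y-t)$ and let $T\to\infty$. This gives
\[
\frac{V(t)}{t^\sigma}=(R-t)^\sigma\Big(c_R+c\int_R^\infty\frac{t\,V(y)\,dy}{(y(y-R))^\sigma\,y\,(y-t)}\Big),\qquad0<t<R .
\]
Taking $t=R/2$ shows $|c_R|\le CR^{\lambda-2\sigma}$. Hence $|(V/t^\sigma)''|\le CR^{\lambda-\sigma-2}$ on $(0,R/2)$. Let $R\to\infty$.
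\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
If $h$ is affine we subtract it, so that $h=0$. Letting $R\to\infty$ in the definition gives $L(v(\cdot+\tau)-v)=\mu(\cdot+\tau)-\mu$. The function $2v-v(\cdot+\tau)-v(\cdot-\tau)$ is positive only at non-contact points. By Lemma~\ref{lem:second}, $v$ is convex. If $\mu=0$, it is also concave.

So assume that $v\ge0$ is not affine and that $0\in Z=\{v=0\}$. The set $\Sigma=\bigcap_{R>0}Z/R$ is a closed convex cone different from $\R^n$. By convexity, $v(\cdot+e)\le v$ for $e\in\Sigma$.

Fix $\gamma<\gamma'<\gamma''<\min\{1,2\sigma\}$ and let $S(R)=\sup_{B_R}v$. Choose $R_j\to\infty$ such that $S(R)R^{-1-\gamma'}$ attains its maximum over $[R_j,\infty)$ at $R_j$. The convex functions $v_j=v(R_j\,\cdot)/S(R_j)$ satisfy $|\nabla v_j|\le C(1+|x|)^{\gamma'}$. A subsequence converges to some $v_\infty\ge0$ with $v_\infty(0)=0$ and $\sup_{B_1}v_\infty=1$. In particular $v_\infty$ is not affine. The functions $f_{j,R}$ have Lipschitz constant at most $CR^{\gamma'-2\sigma}$ in $B_R$. So, as in Lemma~\ref{lem:comp}, $v_\infty$ is an entire solution with measure $\lim\mu_j$, and $f_{j,1}$ is locally bounded.

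By convexity $L^1v_j\le0$, so locally $\mu_j\le C\chi_{Z/R_j}$. If $\Sigma$ had empty interior, we would get $\mu_j\to0$, and $v_\infty$ would be affine. Thus $\Sigma$ has interior points.

We claim that $v_\infty(\cdot+e)=v_\infty$ for every $e\in\partial\Sigma$. Otherwise $v_\infty(\cdot+e)-v_\infty\le-2c<0$ on some ball $B'$. Take $e'\notin\Sigma$ with $\eps=|e'-e|$ small, and let $W=v_j(\cdot+e')-v_j$. For large $j$,
\[
W\le C\eps(1+|x|)^{\gamma'},\qquad W\le-c\ \text{ in }B',\qquad LW\le0\ \text{ in }\{W>0\}.
\]
Moreover $W(0)>0$, since $R_je'\notin Z$. Let $\psi=C'\eps((1+|x|^2)^{\gamma''/2}-1)$ with $C'$ large. Then $W-\psi$ has a positive maximum at some $x_0\in B_1$. By (L2),
\[
0\ge L\psi(x_0)+c\int_{B'}K_\xi(x_0-y)\,dy\ge-C\eps+c'.
\]
This is false for small $\eps$, and the claim follows.

Since $v_\infty$ is not constant, $\partial\Sigma$ lies in a hyperplane. So $\Sigma$ is a half-space, and $v$ depends on one variable only. Its zero set in that variable is a half-line. Lemma~\ref{lem:1d} applies, and $a=0$ because $v$ is locally Lipschitz.
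\end{proof}

\section{Gradient regularity}\label{sec:grad}

\begin{theorem}\label{thm:grad}
Let $\sigma>0$. There is $\alpha=\alpha(n,s,p)>0$ such that every solution in $\Omega$ with $h\in C^{1,\beta}_{\rm loc}(\Omega)$, $\beta\in(0,1)$, belongs to $C^{1,\min\{\alpha,\beta\}}_{\rm loc}(\Omega)$.
\end{theorem}

\begin{theorem}\label{thm:noncrit}
Let $\sigma>0$, and let $u$ be a solution with $h\in C^{1,\beta}_{\rm loc}(\Omega)$. Assume that $\beta<\min\{\sigma,sp\}$, or that $\beta=sp<\sigma$. Then $u\in C^{1,\beta}_{\rm loc}(\{\nabla u\ne0\})$.
\end{theorem}

Both theorems include $h\equiv-\infty$. They are local, so we translate and dilate to have $\overline{B_{10}}\subset\Omega$. From now on constants may depend on $u$ and $h$. By Theorem~\ref{thm:lip} and \eqref{tail}, $u$ is Lipschitz in $B_{10}$ and
\begin{equation}\label{trunc}
\cL^1u=\mu+f\quad\text{in }B_3,\qquad f\in C^{0,\theta}(B_3).
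\end{equation}
We speak of the \emph{noncritical case} if moreover $u\in C^1$ and $\nabla u\ne0$ in $\overline{B_{10}}$.

Let $E(x,r)$ be the essential oscillation of $\nabla u$ in $B_r(x)$. If $E(x,r)\le Cr^\gamma$ for all $x\in B_1$ and $r\le2$, then $u\in C^{1,\gamma}(B_1)$. If this bound fails, we nearly maximize $r^{-\gamma}E(x,r)$ over $x\in B_1$ and $1/k\le r\le2$. We obtain points $x_k$ and radii $r_k\to0$ such that $E_k=E(x_k,r_k)$ satisfies
\begin{equation}\label{select}
E_k/r_k^\gamma\to\infty,\qquad E(x_k,Rr_k)\le2R^\gamma E_k\quad\text{for }1\le R\le2/r_k .
\end{equation}
Let $q_k$ be in the essential range of $\nabla u$ in $B_{r_k}(x_k)$, and set
\[
\xi_k=\frac{q_k}{E_k},\qquad u_k(x)=\frac{u(x_k+r_kx)-u(x_k)}{r_kE_k}=\xi_k\cdot x+v_k(x).
\]

\begin{lemma}\label{lem:blow}
Assume \eqref{select} with $\gamma\le\beta$, and one of the following:
\begin{itemize}
\item[(1)] $\gamma\max\{1,p-1\}<\kappa$;
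\item[(2)] we are in the noncritical case and $\gamma<\kappa$;
\item[(3)] we are in the noncritical case, $\gamma=sp<\sigma$, and $u\in C^{1,\gamma'}(B_3)$ for some $\gamma'>s$.
\end{itemize}
Then Lemma~\ref{lem:comp} applies to $u_k$. The limit $v$ is not affine, and $|\nabla v|\le C(1+|x|)^\gamma$. In cases {\rm(2)} and {\rm(3)}, $|\xi_k|\to\infty$.
\end{lemma}
\begin{proof}
We have $|\nabla v_k|\le2R^\gamma$ in $B_R$ for $1\le R\le2/r_k$. The gradients of the rescaled obstacles oscillate by at most $C(Rr_k)^\beta/E_k\to0$ in $B_R$. Rescaling \eqref{trunc} gives $f_{k,R}=\tilde f_k-\cL_R^{1/r_k}u_k$, where
\[
N_k^{-1}[\tilde f_k]_\theta\le Cr_k^\kappa/N(q_k,E_k).
\]
We have $N(q_k,E_k)\ge cE_k^{\max\{1,p-1\}}$ in general, and $N(q_k,E_k)\ge cE_k$ in the noncritical case. So the right side tends to $0$ in all three cases.

Let $m(\rho)$ be the Lipschitz constant of $v_k$ in $B_{2\rho}$. In general $N(\xi_k,m(\rho))\le CN_k\rho^{\gamma\max\{1,p-1\}}$. In the noncritical case $m(\rho)\le C|\xi_k|$, so $N(\xi_k,m(\rho))\le CN_k\rho^\gamma$. Thus \eqref{far} gives \eqref{adm} in cases (1) and (2).

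In case (3) we have $p<2$ and $\kappa=sp$. In the original variables, \eqref{J2} shows that $\cL^1_{Rr_k}u-L^1_{q_k,Rr_k}u$ has $\theta$-H\"older seminorm at most
\[
C\int_0^1\rho^{p\gamma'-1-sp}d\rho\le C\qquad\text{in }B_{Rr_k}(x_k).
\]
So this difference can be treated like $f$. After rescaling, the linear term has Lipschitz constant at most $CN_kR^{\gamma-2\sigma}$ in $B_R$. Again \eqref{adm} follows.

Since $\nabla v_k$ has oscillation $1$ in $B_1$, Lemma~\ref{lem:comp}(c) shows that $v$ is not affine. In the noncritical case $E_k\to0$, so $|\xi_k|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grad}]
If no $\alpha$ works, there are $\gamma_k\to0$ and solutions $u^{(k)}\notin C^{1,\gamma_k}(B_1)$ whose obstacles are $C^{1,\gamma_k}$. For each of them take one term of the sequence \eqref{select}, with $\gamma=\gamma_k$. Take it so far along that $r_k<1/k$ and that the contributions of $h$ and $f$ in the previous proof are less than $1/k$ on $B_k$. The remaining estimates in case (1) do not depend on the solution. So the limit is a non-affine entire solution for $\cL$ or for some $L_\xi$. It is globally Lipschitz, because $\gamma_k\to0$. This contradicts Theorem~\ref{thm:liou} or Theorem~\ref{thm:class}.
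\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noncrit}]
By Theorem~\ref{thm:grad} we may assume that we are in the noncritical case. Let $\beta<\min\{\sigma,sp\}$. If $u\notin C^{1,\beta}(B_1)$, case (2) of Lemma~\ref{lem:blow} gives a non-affine entire solution for some $L_\xi$ whose gradient has order of growth $\beta<\sigma$. This contradicts Theorem~\ref{thm:class}. If $\beta=sp<\sigma$, the first part gives $u\in C^{1,\gamma'}$ for every $\gamma'\in(s,sp)$. We then repeat the argument using case (3).
\end{proof}

\section{Regularity at the free boundary}\label{sec:fb}

We now reach the exponent $\sigma$. The condition $\sigma<sp$ below means $p(1+s)>2$. It holds for all $p\ge2$, and it is equivalent to $\sigma<\kappa$.

\begin{theorem}\label{thm:opt}
Let $0<\sigma<sp$, and let $u$ be a solution with $h\in C^{1,\beta}_{\rm loc}(\Omega)$, where $\sigma<\beta<1$. Then $u\in C^{1,\sigma}_{\rm loc}(\{\nabla u\ne0\})$. Moreover, there is $\lambda=\lambda(s,p,\beta)>1+\sigma$ with the following property. For every $x_0\in\partial\{u>h\}\cap\{\nabla u\neq0\}$ there is $a(x_0)\in\R^n$ such that
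\begin{equation}\label{expansion}
\big|u(x)-h(x)-\big(a(x_0)\cdot(x-x_0)\big)_+^{1+\sigma}\big|\le C|x-x_0|^\lambda
\end{equation}
near $x_0$, with $C$ locally uniform in $x_0$.
\end{theorem}

If $h\equiv-\infty$, the proof below also applies, and only its last paragraph is needed. We work in the noncritical case of Section~\ref{sec:grad}. Let $v=\chi\,(u-h)$, where $\chi\ge0$ is a cutoff supported in $B_{10}$ and equal to $1$ in $B_5$.

\begin{lemma}\label{lem:lin}
There is $\lambda\in(1+\sigma,1+\min\{\beta,\kappa\})$ such that, for $x_0\in B_1$ and $\xi=\nabla u(x_0)$,
\[
L_\xi v=\mu+g,\qquad|g(x)-g(x_0)|\le C|x-x_0|^{\lambda-2\sigma}\qquad\text{in }B_1(x_0).
\]
\end{lemma}
\begin{proof}
Choose $\gamma<\sigma$ with $\bar p\gamma>\sigma$ and $1+\gamma>2\sigma$. By Theorem~\ref{thm:noncrit}, $u\in C^{1,\gamma}$. Hence $\cL^1u$ and $L_\xi^1u$ are continuous functions, and
\[
g=(L^1_\xi u-\cL^1u)-L^1_\xi h+L_{\xi,1}v+f .
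\]
The last three terms are H\"older continuous with an exponent larger than $1-\sigma$, because $\beta>\sigma$ and $\theta>1-\sigma$.

Let $r=|x-x_0|$ and $q=\nabla u(x)$. By \eqref{J2} with $m=C|z|^\gamma$ and by \eqref{J3},
\[
|\cL^ru(x)-L_q^ru(x)|+|L^r_qu(x)-L^r_\xi u(x)|\le Cr^{1+\bar p\gamma-2\sigma}.
\]
The same bound holds at $x_0$. By \eqref{J2} with $m=C\rho^\gamma$ and $t=r/\rho$, the values of $\cL_r^1u-L^1_{\xi,r}u$ at $x$ and $x_0$ differ by at most
\[
Cr^\theta\int_r^1\rho^{\bar p\gamma-1-\kappa}d\rho\le C\big(r^\theta+r^{1+\bar p\gamma-2\sigma}\big)(1+|\log r|).
\]
Both exponents exceed $1-\sigma$.
\end{proof}

Fix $\lambda'$ with $\lambda<\lambda'<\min\{2,1+\kappa\}$.

\begin{lemma}\label{lem:flat}
For each $A\ge1$ there are $\delta,\rho\in(0,1)$ and $C$ with the following property. Let $w\ge0$ be bounded and continuous, with $0\in\partial\{w>0\}$. Let $L_\xi w=\mu+g$ in $B_{1/\delta}$, where $\mu\ge0$ is carried by $\{w=0\}$. Let $\ell$ be affine, with $|\xi|,|\nabla\ell|\in[1/A,A]$ and $|\ell(0)|\le A$. Suppose that for some $\eps\in(0,\delta]$
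\[
|w-\ell_+^{1+\sigma}|\le\eps(1+|x|)^{\lambda'}\ \text{ in }\R^n,\qquad\osc_{B_{1/\delta}}g\le\delta\eps .
\]
Then there is an affine $\ell'$ with $\sup_{B_1}|\ell'-\ell|\le C\eps$, $|\ell'(0)|\le\rho$, and
\[
|w-(\ell')_+^{1+\sigma}|\le\eps\rho^\lambda(1+|x|/\rho)^{\lambda'}\quad\text{in }\R^n .
\]
\end{lemma}
\begin{proof}
By a rotation we may assume $L_\xi=L_{e_1}=L$, up to a bounded factor. Take a sequence of such data with $\delta_k\to0$ and $\ell_k\to\ell$. It suffices to prove the conclusion along a subsequence, with $\rho$ and $C$ depending only on $A$. Put
\[
\phi_k=\big(w_k-(\ell_k)_+^{1+\sigma}\big)/\eps_k .
\]
Fix a large $R$ and let $\hat\phi_k=\phi_k\chi_{B_{2R}}$. By (L1) and (L4), in $B_R$ we have
\begin{equation}\label{phieq}
L\hat\phi_k=\eps_k^{-1}\big(\mu_k-c_k(\ell_k)_-^{1-\sigma}\big)+G_k,\qquad c_k\ge c>0,\qquad\osc_{B_R}G_k\le C_R .
\end{equation}
On compact subsets of $\{\ell>0\}$ the first term vanishes for large $k$. Testing there gives $|G_k|\le C_R$.

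\emph{Step 1: $w_k=0$ on each compact subset of $\{\ell<0\}$ for large $k$.} Otherwise $w_k(y_k)>0$ for points $y_k$ in such a set. For a fixed large $M$, the function $\phi_k-M|x-y_k|^2$ has a positive local maximum in a slightly larger compact subset. Near that point $\mu_k=0$. So (L2) and \eqref{phieq} give $-C\le C-c/\eps_k$, which is false. Since $0\in\partial\{w_k>0\}$, it also follows that $\ell(0)=0$.

\emph{Step 2: compactness.} Where $\phi_k>0$ we have $w_k>0$, and where $\phi_k<0$ we have $\ell_k>0$. So $L(\pm\hat\phi_k)\le C_R$ in $B_R\cap\{\pm\phi_k>0\}$. Let $\psi\ge0$ be smooth, zero in $B_{R/4}$ and equal to $\sup_k\|\hat\phi_k\|_\infty$ outside $B_{R/2}$. For $d\in(0,1)$, (L1) gives $L(\ell+d)_+^{\sigma/2}\ge c_R>0$ in $B_R\cap\{\ell>-d\}$. By Step 1 and (L2), for large $k$,
\[
|\hat\phi_k|\le C_R'(\ell+d)_+^{\sigma/2}+\psi ,
\]
with $C_R'$ independent of $d$. Together with (L3), this shows that a subsequence of $\phi_k$ converges locally uniformly in $\R^n$. The limit $\phi$ vanishes in $\{\ell\le0\}$ and satisfies $|\phi|\le(1+|x|)^{\lambda'}$. Also $L\phi$ is constant in $\{\ell>0\}$.

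\emph{Step 3: the limit.} Use coordinates $(y,t)$ in which $\ell$ is a positive multiple of $t$. By Lemma~\ref{lem:second}, the second differences of $\phi$ in $y$ vanish. So $\phi=\phi_0(t)+\sum_iy_i\phi_i(t)$. Each $\phi_i$, $i\geq1$, is a difference of two translates of $\phi$, and has order of growth at most $\lambda'-1<1$. Lemma~\ref{lem:1d} gives $\phi_i=a_it_+^\sigma$.

The function $L(x\cdot\nu)_+^{1+\sigma}$ is constant in $\{x\cdot\nu>0\}$ for every $\nu$. Differentiating in $\nu$ shows that $L(y_it_+^\sigma)$ is constant in $\{t>0\}$. So Lemma~\ref{lem:1d} also applies to $\phi_0$. Hence $\phi=(1+\sigma)\ell_+^\sigma m$, where $m$ is affine with coefficients bounded in terms of $A$.

Put $\ell_k'=\ell_k+\eps_km$, so that $\ell_k'(0)\to0$. The functions $(w_k-(\ell_k')_+^{1+\sigma})/\eps_k$ tend to $0$ locally uniformly, and they are bounded by $C(1+|x|)^{\lambda'}$. So they are bounded by $o(1)+C_0|x|^{\lambda'}$, with $C_0=C_0(A)$. Choose $\rho$ with $\rho^{\lambda-\lambda'}\ge C_0$.
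\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Suppose that, for each $k$, \eqref{expansion} fails in $B_1(x_k)$ with $C=k^2$ at some free boundary point $x_k\in B_1$. Let $\gamma=\lambda-1$. If $E(x_k,r)\le kr^\gamma$ for all $r\le2$, then $a=0$ works for large $k$. So there is a largest $r_k$ with $E(x_k,r_k)=kr_k^\gamma$, and \eqref{select} holds. By Lemma~\ref{lem:blow}(2) and Theorem~\ref{thm:class}, along a subsequence
\[
w_k(x)=\frac{v(x_k+r_kx)}{kr_k^\lambda}\to\ell_+^{1+\sigma}
\]
locally uniformly, with $\ell$ nonconstant. Also $|w_k|\le C(1+|x|)^\lambda$ in $\R^n$. By Lemma~\ref{lem:lin}, the right-hand side $g_k$ for $w_k$ satisfies $|g_k(x)-g_k(0)|\le Ck^{-1}|x|^{\lambda-2\sigma}$ in $B_{1/r_k}$.

Fix $A$ large in terms of $\ell$ and $u$, then $\eps_0$ small, and then $k$ large. We apply Lemma~\ref{lem:flat} successively to
\[
\rho^{-j(1+\sigma)}w_k(\rho^jx),\qquad\text{with }\eps_j=\eps_0\rho^{j(\lambda-1-\sigma)},\qquad\ell_0=\ell,\quad\ell_{j+1}(x)=\ell_j'(\rho x)/\rho .
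\]
The hypotheses persist. Indeed, the oscillation of the right-hand side decays like $\eps_j$, we have $|\ell_{j+1}(0)|\le1$, and $|\nabla\ell_{j+1}-\nabla\ell_j|\le C\eps_j$ is summable. Thus $|\nabla\ell_j-a|\le C\eps_j$ for some $a$. From $|\ell_j(0)-\rho\ell_{j+1}(0)|\le C\eps_j$ we get $|\ell_j(0)|\le C\eps_j$. Therefore
\[
|w_k-(a\cdot x)_+^{1+\sigma}|\le C|x|^\lambda\quad\text{in }\R^n,
\]
with $C$ independent of $k$. This is \eqref{expansion} at $x_k$ with constant $Ck<k^2$, a contradiction. So \eqref{expansion} holds uniformly in $B_1$. In particular $u-h\le C|x-x_0|^{1+\sigma}$ at all these free boundary points.

Now suppose that $u\notin C^{1,\sigma}(B_{1/2})$. Select \eqref{select} with $\gamma=\sigma$ and $x_k\in B_{1/2}$. By Lemma~\ref{lem:blow}(2) and Theorem~\ref{thm:class}, the limit is an affine obstacle plus a nonzero function $\ell_+^{1+\sigma}$. So a fixed ball contains both contact and non-contact points of $u_k$, and hence a free boundary point. The growth bound at that point gives $u_k-h_k\le Cr_k^\sigma/E_k\to0$ on every ball. This is a contradiction.
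\end{proof}

\begin{corollary}\label{cor:fb}
In Theorem~\ref{thm:opt}, if $a(x_0)\ne0$, then the free boundary is a $C^{1,\lambda-1-\sigma}$ hypersurface near $x_0$.
\end{corollary}
\begin{proof}
Let $x,y$ be free boundary points near $x_0$, and compare their expansions in $B_{2|x-y|}(x)$. Taking first $x=x_0$, we see that $a$ stays close to $a(x_0)$. We then get
\[
|a(x)-a(y)|\le C|x-y|^{\lambda-1-\sigma},\qquad|a(x)\cdot(y-x)|\le C|x-y|^{\lambda-\sigma}.
\]
By Whitney's extension theorem, the free boundary near $x_0$ is contained in a hypersurface of the stated class. On each side of it, $u-h$ is either everywhere positive or identically zero. By \eqref{expansion} it is positive on one side. Step 1 of Lemma~\ref{lem:flat}, applied to $r^{-1-\sigma}v(x_0+rx)$ as $r\to0$, shows that it vanishes on the other.
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

\begin{theorem}\label{thm:sharp}
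In every dimension there are bounded solutions, with $h$ affine or $h\equiv-\infty$, which have the following properties.
\begin{itemize}
\item[(a)] If $\sigma<0$, then $u$ is not differentiable at some point. If $\sigma=0$, then $u\notin C^{1,\gamma}_{\rm loc}$ for every $\gamma>0$.
\item[(b)] If $\sigma>0$ and $p>3$, then $u\notin C^{1,\sigma}_{\rm loc}$.
\item[(c)] If $\sigma>0$, there is a point where $\nabla u\ne0$ and near which $u\notin C^{1,\gamma}$ for every $\gamma>\min\{\sigma,sp\}$.
\end{itemize}
\end{theorem}
\begin{proof}
By Fubini's theorem, a one-dimensional solution gives a solution in a slab of $\R^n$. So let $n=1$ and $\Omega=(-1,1)$.

\emph{A monotone solution.} Let $h=\xi x$, where $\xi=0$ for (a) and (b), and $\xi=1$ for (c). Note that $p>2$ when $\xi=0$. Let $\psi$ be smooth and nondecreasing, with $\psi=0$ for $x\le0$ and $\psi=1$ for $x\ge1$. Let $u$ be the solution with exterior data
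\[
g=\xi x+\psi\ \text{ on }[-10,10],\qquad g=-M\ \text{ for }x<-10,\qquad g=20\ \text{ for }x>10 .
\]
For large $M$, $g$ is a supersolution in $(-2,2)$. Hence $v=u-\xi x$ is continuous and $0\le v\le\psi$ on $[-10,10]$.

As in \eqref{tail}, write $\cL_3u(x)=F(x,u(x))$ for $x\in\Omega$. For the relevant values of $t$ we have
\[
\partial_xF\le C-cM^{p-1},\qquad0\le\partial_tF\le C(1+M^{p-2}).
\]
When $\xi=1$, the second bound uses that $|t-u(y)|\ge1$ for $t\in[-1,2]$ and $|y|\ge2$. Fix $M$ large. Then, for $x$ and $x+\tau$ in $\Omega$ with $\tau>0$,
\begin{equation}\label{push}
\cL^3u(x+\tau)-\cL^3u(x)\ge\tau\qquad\text{where }v(x)>0\text{ and }v(x+\tau)-v(x)<\tau .
\end{equation}
Testing this with $(v-v(\cdot+\tau)-\eps)_+$ shows that $v$ is nondecreasing. So $\{v>0\}\cap\Omega=(x_0,1)$ for some $x_0\in[0,1)$. We translate $x_0$ to $0$. Write
\[
P=u(x+\tau)-u(x+\tau+z),\qquad Q=u(x)-u(x+z).
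\]

\emph{Proof of (a) and (b).} Take $x=0$. Monotonicity gives $P-Q\le u(\tau)$. If $\sigma<0$, then $u$ is Lipschitz near $0$ by Theorem~\ref{thm:lip}, and $\cL^3u$ is continuous there. If $u(\tau)<\tau$, then \eqref{push} gives
\[
\tau\le Cu(\tau)\int_0^3r^{-1-2\sigma}dr\le Cu(\tau).
\]
So $u(\tau)\ge c\tau$ for all small $\tau>0$, while $u=0$ to the left of $0$.

Let $\sigma\ge0$, and suppose that $u\in C^{1,\gamma}$ near $0$, with $1+\gamma>2\sigma$ and $\gamma(p-1)>2\sigma$. Again $\cL^3u$ is continuous near $0$. Also $u(\tau)\le C\tau^{1+\gamma}$ and $|P|+|Q|\le C|z|(\tau+|z|)^\gamma$. We split at $|z|=\tau$ and subtract the tangent lines in the inner part. This gives
\[
\cL^3u(\tau)-\cL^3u(0)\le C\tau^{1+\gamma(p-1)-2\sigma}+C\tau^{1+\gamma}\int_\tau^3r^{\gamma(p-2)-1-2\sigma}dr=o(\tau),
\]
contradicting \eqref{push}. This excludes every $\gamma>0$ if $\sigma=0$, and it excludes $\gamma=\sigma$ if $p>3$.

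\emph{Proof of (c) when $\sigma\le sp$.} Here $u'(0)=1$. Suppose that $u\in C^{1,\gamma}$ near $0$, with $\sigma<\gamma<\min\{1,2\sigma\}$. Fix $\gamma'\in(\sigma,\gamma)$. Let $b=x_+^{\gamma'}\chi$, where $\chi\geq0$ is a cutoff near $0$ with small support. Put $W=(v(\cdot+\tau)-v)/\tau\ge0$.

Fix a small $\eps>0$. Since $v'\le Cx_+^\gamma$, for small $\tau$ the function $W-\eps b$ has a negative minimum over $[-5,5]$. It is attained at a point $x>0$ in the support of $\chi$, and $W(x)<1$. We have $P-Q=\tau(W(x)-W(x+z))$, so \eqref{push} gives
\[
1\le\eps\ \mathrm{p.v.}\!\int_{|z|<3}\big(b(x)-b(x+z)\big)H(z)\,dz,\qquad H(z)=K(z)\int_0^1J'\big(tP+(1-t)Q\big)dt .
\]
Since $v$ is nondecreasing and $u\in C^{1,\gamma}$ near $0$, we have $H(z)=|z|^{-1-2\sigma}(c_\tau+O(|z|^\gamma))$, with $0<c_\tau\le C$. The leading term contributes at most $C$, because $(-\Delta)^\sigma x_+^{\gamma'}<0$ for $x>0$ by (L1). The error contributes at most $C$, because $\gamma+\gamma'>2\sigma$ and $1+\gamma>2\sigma$. These bounds are uniform in $x$, $\tau$ and $\eps$. So $1\le C\eps$, which is false for small $\eps$.

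\emph{Proof of (c) when $sp<\sigma$.} Now $p<2$, and we take $h\equiv-\infty$. Choose $g$ with $|g|\le2$ and $g=x$ on $[-2,2]$, which takes each rational value in $(-1,1)$ on a set of positive measure. The solution is $C^1$ in $\Omega$ by Theorem~\ref{thm:grad}, and $u(\pm1)=\pm1$. So there is $x_1\in\Omega$ with $u'(x_1)>0$ and $u(x_1)$ a rational number in $(-1,1)$.

Suppose that $u\in C^{1,\gamma}$ near $x_1$, with $sp<\gamma<1$. Fix a small $\delta$. Since $g=u(x_1)$ on a set of positive measure, \eqref{tail} gives, for small $r>0$,
\[
\cL_\delta u(x_1+r)-\cL_\delta u(x_1)\ge cr^{p-1}-Cr .
\]
On the other hand,
\[
\cL^\delta u(x)=\int_0^\delta\big(J(m_-)-J(m_+)\big)z^{-2\sigma}dz,
\]
where $m_\pm$ are the averages of $u'$ between $x$ and $x\pm z$. These averages are bounded away from zero and differ by $O(z^\gamma)$. For $z>r$, they change by $O(rz^{\gamma-1})$ when $x$ moves from $x_1$ to $x_1+r$. Hence
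\[
|\cL^\delta u(x_1+r)-\cL^\delta u(x_1)|\le C\int_0^\delta\min\{z^\gamma,rz^{\gamma-1}\}z^{-2\sigma}dz=o(r^{p-1}),
\]
because $1+\gamma-2\sigma>p-1$. This contradicts $\cL u=0$.
\end{proof}

\end{document}
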